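\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\Qp{{\mathbb Q}_p}
\def\Qpbar{\overline{\mathbb Q}_p}
\def\Cp{{\mathbb C}_p}
\def\Zp{{\mathbb Z}_p}
\def\Gm{{\mathbb G}_m}
\def\An{{\mathbb A}}
\def\OO{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\CC{\mathcal{C}}
\def\XX{\mathcal{X}}
\def\drig{\mathrm{D}^{\dagger}_{\mathrm{rig}}}
\def\dcris{\mathrm{D}_{\mathrm{crys}}}

\title{A Sharp Quantitative Form of the Properness\\ of the Eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonconstant family of two-dimensional Galois pseudo-representations over a smooth connected affinoid curve either lifts to the Coleman--Mazur eigencurve, or has only $O(h)$ members coming from overconvergent eigenforms of slope at most $h$. This order of growth is optimal. The properness of the eigencurve is a special case.
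\end{abstract}

\section{Introduction}

Fix a prime $p$ and a positive integer $N$ prime to $p$. Let $\CC$ be the reduced eigencurve of tame level $N$ (\cite{CM98}, \cite{Buz07}), formed with $U_p$ and the Hecke operators away from $pN$. Let $\Sigma$ consist of $\infty$ and the primes dividing $pN$, and let $\XX$ be the rigid space of two-dimensional pseudo-representations of $G_{\QQ,\Sigma}$ with $p$-modular reduction. Then $\CC$ is a closed subspace of $\XX\times\Gm$, the second coordinate $\alpha$ being the $U_p$-eigenvalue.

Coleman and Mazur asked whether a family of finite slope eigenforms over a punctured disk can acquire infinite slope at the puncture. The statement that it cannot is called the properness of the eigencurve. It was proved for $p=2$, $N=1$ in \cite{BuCa06}, and at integral weights in \cite{Cal08}. Diao and Liu proved it in \cite{DL13} under a non-Liouville condition on the weight and a condition on the residual representation, and then in general in \cite{DL16}. Ye \cite{Ye20} gave a second proof. Analogues for Hilbert eigenvarieties are due to Hattori \cite{Hat16} and Zhu \cite{Zhu26}.

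In all these results the family is assumed to have finite slope at every point but one. In this paper we determine how many points of finite slope are really needed. Let $X$ be a rigid curve over a finite extension $L$ of $\Qp$, and let $u:X\to\XX$ be a morphism. We say that $x\in X(\Qpbar)$ has \emph{finite slope} if $(u(x),\alpha)\in\CC$ for some $\alpha$, and we put
\[
\mathcal{N}_u(h)=\#\{x\in X(\Qpbar) : (u(x),\alpha)\in\CC\text{ for some $\alpha$ with }v_p(\alpha)\leq h\}.
\]
No relation is assumed between the eigenvalues $\alpha$ at different points. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a smooth connected affinoid curve over $L$, and let $u:X\to\XX$ be a nonconstant morphism. Exactly one of the following holds.
\begin{enumerate}
\item[(1)] The morphism $u$ lifts to a morphism $X\to\CC$. The lift is then unique.
\item[(2)] There is a constant $C$ such that $\mathcal{N}_u(h)\leq C(h+1)$ for all $h\geq0$.
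\end{enumerate}
For every $p$ and $N$ there is a morphism $u$ on the closed unit disk which satisfies $(2)$ and has $\liminf_{h\to\infty}\mathcal{N}_u(h)/h>0$.
\end{theorem}

Thus a countable set of eigenforms with unbounded slopes forces a whole family to have finite slope, provided that its counting function is not $O(h)$. In particular, the puncture in the question of Coleman and Mazur can be replaced by a hole of any size and shape.

\begin{cor}\label{cor:main}
Let $X$ be a smooth connected rigid curve over $L$, and let $u:X\to\XX$ be nonconstant. If some affinoid open of $X$ contains uncountably many points of finite slope, then $u$ lifts uniquely to $X\to\CC$. Hence a nonconstant morphism from a connected open subset of $X$ to $\CC$ extends to $X$ as soon as its composite with $\CC\to\XX$ does.
\end{cor}

A family of pseudo-representations on the punctured disk always extends to the disk, because it is bounded \cite[\S2]{DL16}. So the corollary contains the properness theorems of \cite{DL13} and \cite{DL16}, which we do not use.

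Kedlaya--Pottharst--Xiao \cite{KPX14} and Liu \cite{Liu15} propagate the trianguline property from a Zariski dense set to a whole family. They assume that the Frobenius eigenvalues are interpolated by an invertible analytic function, which in Theorem \ref{main} is the conclusion. When the weight is constant on $X$, the bound in (2) comes from the quadratic lower bound for the Newton polygon of $U_p$, as in Wan \cite{Wan98}. The new case is that of varying weight. Our example for optimality exhibits forms of infinite slope as limits of forms of finite slope, a phenomenon found by Coleman and Stein \cite{CS04}.

As in \cite{DL13}, we use Kisin's crystalline periods \cite{Kis03} to reduce to a local statement.

\begin{theorem}\label{local}
Let $X$ be a smooth connected affinoid curve over $L$. Let $V$ be a family of two-dimensional representations of $G_{\Qp}$ on $X$ with Sen polynomial $T(T+\kappa)$, where $\kappa$ is nonconstant. Then there is a constant $C$ with the following property. For every $h\geq C$, there are at most $Ch$ points $x\in X(\Qpbar)$ such that $\varphi$ has an eigenvalue $\alpha$ on $\dcris^+(V_x)$ with $C<v_p(\alpha)\leq h$.
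\end{theorem}

We regard a period as a solution of a differential equation on an annulus, and we work near a point of the Berkovich space of $X$. Near a point which is not of type 1, we show that the winding numbers of the periods are the values of an analytic function. A winding number is an integer of the same size as the slope, and the bound follows. This part adapts to families the method of Dwork and Robba \cite{DR77} for separating solutions by their growth on a generic disk.

Near a point of type 1 we argue by contradiction. If there are $M$ periods of slope at most $h$, with $M/h$ large, we interpolate them by an approximate period over the family. Here the obstacle of \cite{DL13} reappears: the approximate period has poles at the integral weights, and these are dense in $\Zp$. We show that its Frobenius eigenvalue nevertheless has constant absolute value away from very small disks. Taking the Wronskian with a true period then gives a linear relation between the slope and the weight of that period, and this leaves only $O(h)$ possibilities. The last step uses that $V$ has rank two, and the argument gives no explicit value for $C$.

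\subsection*{Plan of the paper}
Section 2 describes the $(\varphi,\Gamma)$-module of $V$ in coordinates. Section 3 proves Theorem \ref{local}, and Section 4 deduces Theorem \ref{main} and its corollary. Two elementary estimates are proved in the appendix.

\subsection*{Notations}
We normalize $v_p(p)=1$ and $|p|=p^{-1}$, and $\log_p$ is the real logarithm to base $p$. The cyclotomic character $\chi$ has Sen weight $1$. We fix a compatible system $(\zeta_{p^m})$ of primitive $p$-power roots of unity and put $\Gamma=\mathrm{Gal}(\Qp(\zeta_{p^\infty})/\Qp)$. A morphism is nonconstant if its image is not a single point. The completed residue field of a Berkovich point $\xi$ is $\HH(\xi)$.

For a Laurent series $f=\sum f_jz^j$ with coefficients in a Banach space, put $|f|_r=\max|f_j|r^j$. The function $\log_p|f|_r$ is convex in $\log_pr$. For a closed annulus $U$, let $|f|_U$ be the larger of the norms at its two boundary radii. Vectors and matrices have the maximum norm. The letters $c$ and $C$ denote positive constants which may change from line to line.

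\section{Families of Galois representations}

In Sections 2 and 3, $X$ and $V$ are as in Theorem \ref{local}.

\subsection{The module $\drig(V)$}

We use the following standard facts (\cite{Ber02}, \cite{BC08}, \cite{KL10}, \cite[\S2]{KPX14}). The $(\varphi,\Gamma)$-module $D=\drig(V)$ is a vector bundle of rank two on $X\times\{r\leq|z|<1\}$, for some $r<1$, and its formation commutes with specialization. Here $\varphi(z)=(1+z)^p-1$, and we put $t=\log(1+z)$. The Lie algebra of $\Gamma$ acts through an $\OO(X)$-linear operator $\nabla$, which commutes with $\varphi$ and lies over the derivation $t(1+z)\frac{d}{dz}$. At a zero of $t$ it induces the Sen operator. Finally, $\dcris^+(V_x)=D_x^{\Gamma}$ (see \cite[\S4.2]{Bel15}).

We extend scalars in $X$ and $D$ to $\Cp$, replace $X$ by a connected component, and regard it as a Berkovich space.

\begin{defn}
A \emph{period} at $x\in X(\Qpbar)$ is a nonzero element $s\in D_x^{\varphi=\alpha,\Gamma=1}$, for some $\alpha\in\Cp^\times$. Its \emph{slope} is $v_p(\alpha)$. A subset $Y\subset X$ is \emph{sparse} if there is a constant $C$ such that, for every $h\geq C$, at most $Ch$ points of $Y$ carry a period with slope in $(C,h]$.
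\end{defn}

A finite union of sparse sets is sparse, and $X$ is compact. So to prove Theorem \ref{local} it suffices to find a sparse neighborhood of each point of $X$.

\begin{lemma}\label{degree}
A nonconstant function $f$ on a smooth connected affinoid curve over $\Cp$ takes each value a uniformly bounded number of times, counted with multiplicity.
\end{lemma}

\begin{proof}
Choose a finite flat map to the closed unit disk. The norms of the functions $f-a$, for $a\in\Cp$, are nonzero elements of one finite-dimensional subspace of $\Cp\langle x\rangle$. This subspace has an orthonormal basis. So the reductions of its elements of norm $1$ are polynomials of bounded degree.
\end{proof}

Fix such a bound $e\geq1$ for $\kappa$, and put
\[
\ell=2e^2+1,\qquad z_i=\zeta_{p^{m_0+i}}-1,\qquad r_i=|z_i|,\qquad \An=\{r_{-2}\leq|z|\leq r_{\ell+1}\}.
\]
Here $m_0\geq4$ is so large that $D$ is defined for $|z|\geq r_{-2}$. Note that $r_{i+1}=r_i^{1/p}$, and that $\varphi$ maps the point $z_{i+1}$ to $z_i$.

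For $\xi\in X$, the fiber $D_\xi$ is free on $\An$, because the ring of functions on a closed annulus over a field is principal. By approximating a basis, we see that $D$ is free on $Y\times\An$ for some affinoid neighborhood $Y$ of $\xi$. Since our problem is local, we replace $X$ by $Y$. We may also assume that $\det V$ is free. Then $\det D$ has a generator on which $\nabla=-\kappa$ and $\varphi=\delta$, where $\delta\in\OO(X)$ has absolute value $1$ everywhere. Choose a basis of $D$ on $X\times\An$ whose exterior product is this generator. Sections of $D$ are now column vectors, and
\begin{equation}\label{eq:matrices}
\varphi(s)=P\cdot s(\varphi(z)),\qquad \nabla s=t(1+z)s'+Gs,\qquad \det P=\delta,\qquad \mathrm{tr}\,G=-\kappa .
\end{equation}

We will use sections with coefficients in $\OO(X)$, in a quotient of $\OO(X)$ with the quotient norm, or in a field $\HH(\xi)$. Uniformly in all these cases,
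\begin{equation}\label{eq:frob}
\log_p|\varphi(s)|_{r^{1/p}}=\log_p|s|_r+O(1)\qquad(r_{-2}\leq r\leq r_\ell).
\end{equation}
Writing $\mu_i(s)=\log_p|s|_{r_i}$, convexity gives
\begin{equation}\label{eq:convex}
\mu_i(s)-\mu_{i-1}(s)\leq p\,\bigl(\mu_{i+1}(s)-\mu_i(s)\bigr).
\end{equation}

\begin{lemma}\label{period}
Let $s$ be a period at $x$ with eigenvalue $\alpha$. Then $s$ converges on $\An$, and the following hold with constants independent of $x$ and $s$.
\begin{enumerate}
\item[(i)] We have $\mu_{i+1}(s)-\mu_i(s)=v_p(\alpha)+O(1)$ for $-2\leq i\leq\ell$, and $v_p(\alpha)\geq-C$.
\item[(ii)] If $s$ vanishes at a point of $\An$, then $\kappa(x)$ is an integer in $[1,v_p(\alpha)+C]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $s=\alpha\psi(s)$, where $\psi$ is the usual left inverse of $\varphi$. Since $\psi$ enlarges the annulus of convergence, $s$ converges on $\An$. Part (i) follows from \eqref{eq:frob} and \eqref{eq:convex}.

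As $\nabla s=0$, the section $s$ can only vanish at zeros of $t$. By the actions of $\varphi$ and $\Gamma$, it vanishes to the same order $j$ at all of them. If $j\geq1$, then $-j$ is an eigenvalue of the Sen operator, so $\kappa(x)=j$. The proof of (i), applied to $t^{-j}s$, gives $v_p(\alpha)-j\geq-C$.
\end{proof}

We call the periods in (ii) \emph{critical}. By Lemma \ref{degree}, only $O(h)$ points carry a critical period of slope at most $h$.

\subsection{Truncation at a root of unity}

For $0\leq i\leq\ell+1$ let $U_i=\{r_0^2/r_i\leq|z|\leq r_i\}$. Thus $U_0$ is the circle of radius $r_0$, and every $U_i$ lies in $\{|z|\geq r_{-1}\}$. Put
\[
\omega_j=(z/z_0-1)^j\,(z/z_0)^{-\lfloor j/2\rfloor}\qquad(j\geq0).
\]
Up to signs, these functions are obtained from the monomials $(z/z_0)^k$, in the order $k=0,1,-1,2,-2,\dots$, by a unitriangular integral matrix. So they form an orthogonal basis of $\OO(U_i)$, with $|\omega_j|_{U_i}=(r_i/r_0)^{\lceil j/2\rceil}$.

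Let $\Pi_n$ be the projection onto the span of $\omega_0,\dots,\omega_{n-1}$. The function $t$ is a local coordinate at $z_0$, and $\omega_j$ vanishes there to order $j$. Hence $\Pi_ns$ depends only on the expansion $s=\sum a_jt^j$ at $z_0$ modulo $t^n$. In particular it is defined for formal series.

\begin{lemma}\label{trunc}
Let $\theta=(r_\ell/r_{\ell+1})^{1/2}<1$. For $0\leq i\leq\ell$ and $n\geq1$, we have
\[
|s-\Pi_ns|_{U_i}\leq\theta^n|s|_{U_{i+1}},\qquad |a_j|\leq C^j|s|_{r_0},\qquad |\Pi_ns|_{U_{\ell+1}}\leq C^n\max_{j<n}|a_j|.
\]
\end{lemma}

\begin{proof}
The first inequality follows from the norms of the $\omega_j$. The second is Cauchy's estimate on a small disk around $z_0$. For the third, write $\Pi_ns=\Pi_n(\sum_{j<n}a_jt^j)$, and note that $\Pi_n$ has norm $1$ and that $t$ is bounded on $U_{\ell+1}$.
\end{proof}

\section{Periods of large slope}

\subsection{Points of type 2, 3 and 4}

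\begin{prop}\label{generic}
Every point $\xi\in X$ which is not of type $1$ has a sparse neighborhood.
\end{prop}

Choose $r\in(r_0,r_1)$ such that no positive power of $r$ lies in $|\HH(\xi)^\times|$. For a Banach algebra $B$, let $B_r$ be the ring of Laurent series $\sum b_jz^j$ over $B$ with $|b_j|r^j\to0$ as $|j|\to\infty$. In this subsection $|\cdot|$ means $|\cdot|_r$. If $F$ is $\Cp$ or $\HH(\xi)$, each nonzero element of $F_r$ has a unique dominant monomial, so $F_r$ is a field.

Let $Y$ be an affinoid neighborhood of $\xi$ and let $b\in\OO(Y)_r$. The function $x\mapsto|b(x)|$ is continuous, so the norm of $b$ tends to $|b(\xi)|$ as $Y$ shrinks. If $b(\xi)\neq0$, then $b$ becomes invertible as $Y$ shrinks.

For a scalar or square matrix $g$, define $g_0=1$, $g_{m+1}=g_m'+g_mg$, and
\[
g^{[m]}=z^mg_m/m!,\qquad E_g(w)=\sum_{m\geq0}g^{[m]}w^m .
\]
Then $E_g$ is the solution of $dE/dw=zg(z+zw)E$ with $E(0)=1$. Hence $\det E_g=E_{\mathrm{tr}\,g}$. For scalars we have $E_{g+\tilde g}=E_gE_{\tilde g}$ and $E_{f'/f}=f(z+zw)/f(z)$.

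The operator $\partial^{[m]}=\frac{z^m}{m!}\frac{d^m}{dz^m}$ multiplies $z^j$ by $\binom jm$, so it has norm at most $1$. In particular the coefficients of $E_{f'/f}$ have norm at most $1$. A period satisfies $s'=As$, and therefore $\partial^{[m]}s=A^{[m]}s$, where
\[
A=-\frac{G}{t(1+z)},\qquad \mathrm{tr}\,A=\kappa\,t'/t .
\]

\begin{lemma}\label{unbounded}
At $\xi$, the series $E_{\kappa t'/t}$ and $E_A$ have unbounded coefficients.
\end{lemma}

\begin{proof}
It suffices to treat the first series, which is the determinant of the second. Let $\OO$ be the valuation ring of $\HH(\xi)_r$. The dominant monomial of $t$ has degree $d=p^{m_0}$. So $t(z+zw)/t(z)=1+y$, where $y\in w\OO[[w]]$ reduces to $w^d$. By Weierstrass division, $\OO[[w]]$ is free of rank $d$ over $\OO[[y]]$.

Suppose that $E_{\kappa t'/t}=(1+y)^{\kappa(\xi)}$ lies in $\OO[[w]][1/p]$. Its norm lies in $\OO[[y]][1/p]$. By taking logarithmic derivatives, we see that this norm is a nonzero constant times $(1+y)^{d\kappa(\xi)}$. A binomial series has bounded coefficients only if its exponent is in $\Zp$. But $\kappa(\xi)\notin\Cp$, since for $a\in\Cp$ all zeros of $\kappa-a$ are of type 1.
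\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
By symmetry it suffices to count the pairs $(x,s)$ in which $s=(s_1,s_2)$ is a period at $x$ with $|s_1|\geq|s_2|$. We may assume that $\xi$ is in the closure of the set of these $x$. The quotient $f_s=s_2/s_1$ has norm at most $1$ and is a zero of the Riccati operator
\[
R(f)=f'-A_{21}-(A_{22}-A_{11})f+A_{12}f^2 .
\]
With $g(f)=A_{22}-A_{11}-2A_{12}f$, we have
\begin{gather}
R(f_0+f_1)=R(f_0)+f_1'-g(f_0)f_1+A_{12}f_1^2,\label{eq:riccati}\\
s_1'/s_1=A_{11}+A_{12}f_s,\qquad g(f_s)=\kappa(x)t'/t-2s_1'/s_1.\label{eq:logder}
\end{gather}
We will show that the $f_s$ are the specializations of one analytic function.

\emph{Approximation.} Let $0<\epsilon<1$. By Lemma \ref{unbounded}, some matrix $A^{[m]}$ has a row $(a,b)$ of norm greater than $1/\epsilon$ at $\xi$. From $|A^{[m]}s|\leq|s|$ we get $|a(x)+b(x)f_s|\leq1$. Hence $|a|\leq\max(1,|b|)$ at each of our points $x$, and therefore at $\xi$. So $|b(\xi)|>1/\epsilon$. On a small affinoid neighborhood $Y$ of $\xi$, the element $f_0=-a/b\in\OO(Y)_r$ thus satisfies
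\[
|f_0(x)-f_s|\leq\epsilon\qquad\text{for all pairs $(x,s)$ with $x\in Y$.}
\]
The inequalities $|f_0|\leq1$ and $|R(f_0)|\leq C\epsilon$ hold at these $x$, and hence at $\xi$. After shrinking $Y$, we have $|f_0|\leq2$ and $|R(f_0)|\leq C\epsilon$ on $Y$, with $C$ independent of $\epsilon$.

\emph{A left inverse.} By Lemma \ref{unbounded} there is an integer $m_1$, independent of $\epsilon$, such that $\max_{m\leq m_1}|(\kappa t'/t)^{[m]}|>2$ near $\xi$. By \eqref{eq:logder}, the series $E_{g(f_s)}$ and $E_{\kappa(x)t'/t}$ differ by a factor with constant term $1$ and integral coefficients. So $\max_{m\leq m_1}|g(f_s)^{[m]}|>2$ for $x$ near $\xi$. If $\epsilon$ is small, the same holds with $f_0(x)$ in place of $f_s$.

Put $g=g(f_0)$. Passing to $\xi$, we find $m\leq m_1$ with $|g^{[m]}(\xi)|\geq2$. Shrink $Y$ so that $g^{[m]}$ has an inverse of norm less than $1$. Division of differential operators gives
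\[
\partial^{[m]}-g^{[m]}=\mathcal{Q}\circ\Bigl(\frac d{dz}-g\Bigr),
\]
where the norm of $\mathcal Q$ is bounded in terms of $m_1$ and $|g|$. The left side has an inverse of norm less than $1$. Hence $\frac d{dz}-g$ has an $\OO(Y)$-linear left inverse $\Lambda$ on $\OO(Y)_r$, whose norm is bounded independently of $\epsilon$.

\emph{Interpolation.} For small $\epsilon$, the map $f_1\mapsto-\Lambda(R(f_0)+A_{12}f_1^2)$ is a contraction of the ball of radius $\epsilon^{1/2}$. This holds over $Y$ and also at each point of $Y$. Let $f_1\in\OO(Y)_r$ be the fixed point. By \eqref{eq:riccati}, $f_s-f_0(x)$ is a fixed point at $x$. So $f=f_0+f_1$ satisfies $f(x)=f_s$ for all pairs $(x,s)$ with $x\in Y$.

\emph{Counting.} Let $\nu\in\OO(Y)$ be the coefficient of $z^{-1}$ in $A_{11}+A_{12}f$. By \eqref{eq:logder}, $\nu(x)$ is the residue of $s_1'/s_1$. This is an integer, namely the degree of the dominant monomial of $s_1$. It is the slope of a supporting line at $\rho=r$ of the convex function $\log_p\rho\mapsto\log_p|s|_\rho$. Therefore
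\[
\frac{\mu_0(s)-\mu_{-1}(s)}{\log_p(r_0/r_{-1})}\leq\nu(x)\leq\frac{\mu_2(s)-\mu_1(s)}{\log_p(r_2/r_1)} .
\]
Both numerators equal $v_p(\alpha)+O(1)$, by Lemma \ref{period}. We may assume that $Y$ is connected. If $\nu$ is constant, the slopes are bounded. If not, the points with slope at most $h$ lie in $O(h)$ fibers of $\nu$, and Lemma \ref{degree} applies.
\end{proof}

\subsection{Points of type 1: approximate periods}\label{sec:approx}

A point of type 1 has a neighborhood which is a closed disk centered at that point. So Theorem \ref{local} follows from Proposition \ref{generic} and the next statement.

\begin{prop}\label{rigid}
Suppose that $X$ is the closed unit disk, with coordinate $x$. Then $X_0=\{|x|\leq p^{-1}\}$ is sparse.
\end{prop}

For the rest of Section 3, suppose that $X_0$ is not sparse. Then there is a sequence of pairs $(h,M)$, with $h\geq1$ and $M/h\to\infty$, such that $M$ distinct points of $X_0$ carry periods of slope at most $h$. Put
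\[
H=\lceil(Mh)^{1/2}\rceil,\qquad n=\lceil(MH)^{1/2}\rceil .
\]
Then $H\to\infty$, $H=o(n)$ and $n=o(M)$. All asymptotic notation refers to this sequence, and we discard finitely many terms without comment.

Write $G=\sum G_jt^j$ at $z_0$. The matrix $G_0$ has characteristic polynomial $T(T+\kappa)$. As $\OO(X)$ is principal, the kernel of $G_0$ is a direct summand generated by a vector $v$. Choose a linear form $\lambda$ with $\lambda(v)=1$. The recursion
\begin{equation}\label{eq:recursion}
\sigma_0=v,\qquad (G_0+j)\sigma_j=-\sum_{i=1}^jG_i\sigma_{j-i}
\end{equation}
defines a formal solution $\sigma=\sum\sigma_jt^j$ of $\nabla\sigma=0$ over the fraction field of $\OO(X)$. As in \cite{Kis03}, its denominators are controlled by
\[
q_k=\prod_{0\leq j<k}(\kappa-j).
\]
Indeed $\det(G_0+j)=j(j-\kappa)$ and $|k!|\geq p^{-k}$, so
\begin{equation}\label{eq:denom}
q_k\sigma_j\in\OO(X)^2\quad\text{and}\quad|q_k\sigma_j|\leq C^k\qquad(j<k).
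\end{equation}
For $0\leq i\leq\ell$ define a linear form on sections by
\[
\lambda_i(s)=\lambda\bigl(P(z_1)^{-1}\cdots P(z_i)^{-1}s(z_i)\bigr).
\]
Then $\lambda_{i+1}(\varphi(s))=\lambda_i(s)$.

In the next two lemmas, the estimates at $\xi$ may depend on $\xi$. We will use that $\inf_{j\in\ZZ}|\kappa(\xi)-j|>0$ when $\xi$ is of type 2.

\begin{lemma}\label{interp}
Let $\xi\in X_0$ be of type $2$. There is a sequence of sections $s$ of $D_\xi$ on $\An$ with
\[
\lambda_0(s)=1,\qquad|s|_{\An}\leq p^{O(H)},\qquad|\nabla s|_{\An}\leq p^{-M+O(H)} .
\]
\end{lemma}

\begin{proof}
Fix an integer $C_1$ with $\theta^{C_1}\leq p^{-2}$, and put $k=C_1H$. Discard those of our $M$ points at which $q_k$ vanishes. There remain $M'=M-O(H)$ points $x_i$, with periods $s_i$ and eigenvalues $\alpha_i$. Let $Q=\prod(x-x_i)$ and $B=\OO(X)/(Q)\cong\Cp^{M'}$. With the quotient norm, $B$ is isometric to the space of polynomials of degree less than $M'$ with the Gauss norm.

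Let $W$ be the space of sections over $B$ whose value at each $x_i$ is a scalar multiple of $s_i$. It has dimension $M'$. Frobenius acts on it by an automorphism $\Phi$ with eigenvalues $\alpha_i$.

We first bound the norm of $\Phi$. Let $\mu$ be the supremum of $\mu_{-1}(w)-\mu_0(w)$ over nonzero $w\in W$. It is finite because $W$ has finite dimension. Applying \eqref{eq:convex} to $\Phi w$, and then \eqref{eq:frob}, we get
\[
\mu\geq p\bigl(\mu_0(\Phi w)-\mu_1(\Phi w)\bigr)=p\bigl(\mu_{-1}(w)-\mu_0(w)\bigr)+O(1).
\]
So $\mu\geq p\mu-O(1)$, that is, $\mu\leq O(1)$. By \eqref{eq:frob},
\begin{equation}\label{eq:W}
|\Phi w|_{r_0}\leq C|w|_{r_0},\qquad|w|_{r_{-2}}\leq C|w|_{r_0},\qquad|w|_{r_{\ell+1}}\leq C|\Phi^{-\ell-1}w|_{r_0}.
\end{equation}

The space $W$ has an orthonormal basis for $|\cdot|_{r_0}$, being a finite-dimensional subspace of a space which has one. Consider the elementary divisors of $\Phi^{\ell+1}$ in this basis. Their valuations are at least $-C$, and their sum is at most $(\ell+1)Mh$. So only $O(Mh/H)=O(H)$ of these valuations exceed $H$. By \eqref{eq:W}, there is a subspace $W'\subset W$ of codimension $O(H)$ on which
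\[
|w|_{\An}\leq Cp^H|w|_{r_0}.
\]
By Lemma \ref{trunc} and the choice of $k$, every $w\in W'$ satisfies $|w|_{r_0}=|\Pi_kw|_{r_0}$.

Since $q_k(x_i)\neq0$, each $s_i$ is a multiple of $\sigma(x_i)$ modulo $t^k$. So there is a linear map $b:W\to B$ with $w\equiv b(w)q_k\sigma\pmod{t^k}$. By \eqref{eq:denom} and Lemma \ref{trunc},
\[
|w|_{\An}\leq p^{O(H)}|b(w)|\qquad(w\in W').
\]
In particular $b$ is injective on $W'$, and $b(W')$ has codimension $O(H)$ in $B$. We can therefore choose $w\in W'$ such that $b(w)$ is a polynomial $b_0$ of degree $O(H)$ and norm $1$.

Lift the coefficients of $w$ to polynomials of degree less than $M'$. We obtain a section $\tilde w$ over $\OO(X)$ with $|\tilde w|_{\An}\leq p^{O(H)}$. Both $\nabla\tilde w$ and $\lambda_0(\tilde w)-b_0q_k$ are divisible by $Q$ and have norm at most $p^{O(H)}$. As $Q$ has norm $1$ on $X$ and norm $p^{-M'}$ on $X_0$, both have norm at most $p^{-M+O(H)}$ on $X_0$. On the other hand, $|b_0(\xi)q_k(\xi)|\geq p^{-O(H)}$. So the value of $\tilde w/\lambda_0(\tilde w)$ at $\xi$ has the required properties.
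\end{proof}

We now pass to an object whose poles are known. Put
\[
S=\Pi_n\sigma,\qquad\beta_i=\lambda_i(S),\qquad\beta=\beta_1 .
\]
By \eqref{eq:denom}, $q_nS$ and $q_n\beta_i$ are holomorphic on $X$. Also $\beta_0=1$. Let $U'=U_\ell\cap\varphi^{-1}(U_\ell)$. This annulus has outer radius $r_\ell$ and inner radius in $[r_0,r_1]$.

\begin{lemma}\label{typetwo}
At every point $\xi\in X_0$ of type $2$, we have $|S|_{U_\ell}\leq p^{o(n)}$ and
\begin{equation}\label{eq:errors}
\max\bigl\{\,|\nabla S|_{U_\ell},\ |S-\beta\varphi(S)|_{U'},\ |\beta_\ell-\beta^\ell|\,\bigr\}\leq\theta^np^{o(n)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ be any section of $D_\xi$ on $U_{\ell+1}$, and write $s-\lambda_0(s)\sigma=\sum a_jt^j$. Then $\lambda(a_0)=0$, and $(G_0+j)a_j+\sum_{i\geq1}G_ia_{j-i}$ is the coefficient of $t^j$ in $\nabla s$. At $\xi$, the matrix $G_0$ is injective on $\ker\lambda$. Solving successively, as for \eqref{eq:recursion}, gives $|a_j|\leq C^n|\nabla s|_{r_0}$ for $j<n$. By Lemma \ref{trunc},
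\[
|s-\lambda_0(s)S|_{U_\ell}\leq\max\bigl\{\theta^n|s|_{U_{\ell+1}},\ C^n|\nabla s|_{r_0}\bigr\}.
\]

Write $\approx$ for equality up to an error of norm at most $\theta^np^{o(n)}$. Apply the last inequality to the section $s$ of Lemma \ref{interp} and to $\varphi(s)$. Since $H=o(n)$ and $n=o(M)$, we obtain
\[
s\approx S,\qquad\varphi(s)\approx aS\approx as\qquad\text{on }U_\ell,
\]
where $a=\lambda_0(\varphi(s))$ has norm at most $p^{O(H)}$. We also have $|\varphi(s)|_{r_1}\geq c$, because $\lambda_0(s)=1$. Hence $|a|\geq p^{-O(H)}$. Now $\lambda_i(s)=\lambda_{i+1}(\varphi(s))\approx a\lambda_{i+1}(s)$, so $\beta_i\approx a^{-i}$ for $i\leq\ell$. All the assertions follow.
\end{proof}

\subsection{Specialization}

Call a sequence \emph{moderate} if its norm is at most $p^{o(n)}$, and \emph{negligible} if its norm is at most $p^{-cn}$ for some $c>0$. For $\gamma>0$ and $0\leq j<n$, put
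\[
\Omega_j(\gamma)=\{y\in X_0:|\kappa(y)-j|<p^{-\gamma n}\},\qquad\Omega(\gamma)=\bigcup_{0\leq j<n}\Omega_j(\gamma).
\]
The point of the next proposition is that $\eta$ does not depend on $y$.

\begin{prop}\label{special}
There is a sequence of real numbers $\eta$, with $-C\leq\eta\leq o(n)$, which has the following property. For every $y\in X_0(\Cp)$ there are a moderate sequence of sections $s^\sharp$ of $D_y$ on $U_\ell$ and a sequence $\beta^\sharp\in\Cp$ such that
\begin{enumerate}
\item[(i)] $|s^\sharp|_{r_0}=1$ and $\log_p|\beta^\sharp|=\eta$;
\item[(ii)] $\nabla s^\sharp$ is negligible on $U_\ell$, and $s^\sharp-\beta^\sharp\varphi(s^\sharp)$ is negligible on $U'$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\epsilon>0$ with $\theta p^{(\ell+3)\epsilon}\leq1$. The three expressions in \eqref{eq:errors} have denominators $q_n$, $q_n^2$ and $q_n^\ell$. By Lemma \ref{typetwo} and Lemma \ref{maximum} of the appendix, the following hold uniformly on $X_0\setminus\Omega(\epsilon)$: we have $|S|_{U_\ell}\leq p^{(\epsilon+o(1))n}$, and the left side of \eqref{eq:errors} is at most $p^{-2\epsilon n}$. We claim that
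\begin{equation}\label{eq:beta}
-C\leq\log_p|\beta|\leq(\epsilon/\ell+o(1))n\qquad\text{on }X_0\setminus\Omega(\epsilon).
\end{equation}
The upper bound follows from $|\beta_\ell|\leq C|S|_{U_\ell}$ and $|\beta_\ell-\beta^\ell|\leq1$. For the lower bound, note that $|S|_{r_0}\geq c$ because $\beta_0=1$. By convexity,
\[
|S|_{r_i}\geq|S|_{r_0}^2/|S|_{U_\ell}\geq p^{-(\epsilon+o(1))n}\qquad(i=1,2).
\]
This exceeds $|S-\beta\varphi(S)|_{U'}$. So \eqref{eq:frob} gives $\mu_i(S)-\mu_{i-1}(S)=\log_p|\beta|+O(1)$ for $i=1,2$, and the lower bound follows from \eqref{eq:convex}.

Next we show that $|\beta|$ is constant on $X_0\setminus\Omega(\epsilon/2)$. The function $\kappa-j$ has at most $e$ zeros, and its norm on $X_0$ is bounded below independently of $j$. So for $\epsilon/2\leq\gamma\leq\epsilon$, the set $\Omega_j(\gamma)$ is a disjoint union of at most $e$ open disks. Each of them contains a zero of $\kappa-j$ and has radius at most $Cp^{-\epsilon n/(2e)}$. The sets for different $j$ are disjoint, because $|j-j'|>1/n$.

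Fix $j$ such that these sets are nonempty. The number of disks in $\Omega_j(\gamma)$ is monotone in $\gamma$, so it is constant on a subinterval of $[\epsilon/2,\epsilon]$ of length at least $\epsilon/(2e)$. Since $\ell>2e^2$, we can fix a number $\epsilon_1$, independent of $j$ and $n$, with $e\epsilon/\ell<\epsilon_1<\epsilon/(2e)$. Choose $\gamma$ and $\gamma'=\gamma+\epsilon_1$ in the subinterval. Each disk $\Delta$ of $\Omega_j(\gamma)$ contains exactly one disk $\Delta'$ of $\Omega_j(\gamma')$. The ratio of their radii is at least $p^{\epsilon_1n/e}$, again because $\kappa-j$ has at most $e$ zeros.

The annulus $\Delta\setminus\Delta'$ does not meet $\Omega(\epsilon)$, so $\beta$ has no zeros or poles on it. There $\log_p|\beta|$ is an affine function of the logarithm of the radius, whose slope is the degree of $\mathrm{div}(\beta)$ on $\Delta'$. Since $\epsilon_1/e>\epsilon/\ell$, the bounds \eqref{eq:beta} force this integer to be $0$. All zeros and poles of $\beta$ on $X_0$ lie in the disks $\Delta'$. So $\beta$ has as many zeros as poles in each disk of $\Omega(\epsilon/2)$. It follows that $\log_p|\beta|$ has a constant value $\eta$ on $X_0\setminus\Omega(\epsilon/2)$. We have $\eta\geq-C$ by \eqref{eq:beta}, and $\eta\leq o(n)$ by Lemma \ref{typetwo} at the Gauss point of $X_0$.

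Now let $y\in X_0(\Cp)$. By the bound on the radii, there is a point $y'\in X_0(\Cp)\setminus\Omega(\epsilon/2)$ with $|y'-y|\leq p^{-\epsilon n/(3e)}$. Let $\beta^\sharp=\beta(y')$, and let $s^\sharp$ be the vector $S(y')$, rescaled so that $|s^\sharp|_{r_0}=1$. As $|S(y')|_{r_0}\geq c$, condition (ii) holds for the operators $\nabla$ and $\varphi$ of $D_{y'}$.

Both $\beta^\sharp$ and its inverse are moderate. Hence \eqref{eq:frob} and the second relation in (ii) show that $s^\sharp$ is moderate at the radii $r_1,\dots,r_\ell$ in turn. They then show that it is moderate at the inner radius of $U_\ell$, whose $p$-th root lies in $[r_0,r_1]$. So $s^\sharp$ is moderate on $U_\ell$. Finally, $G(y')-G(y)$ and $P(y')-P(y)$ are negligible, so (ii) also holds for the operators of $D_y$.
\end{proof}

\subsection{Wronskians}

\begin{lemma}\label{wronskian}
Let $s$ be a non-critical period at $y\in X_0$, with eigenvalue $\alpha$. Every subsequence has a further subsequence along which one of the following holds:
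\begin{enumerate}
\item[(a)] $\eta=v_p(\alpha)$;
\item[(b)] $\eta+v_p(\alpha)$ is a nonnegative integer, and it tends $p$-adically to $\kappa(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $s$ vanishes nowhere, there is a section $s^*$ on $U_\ell$ with $\det(s,s^*)=1$. Take $s^\sharp$ and $\beta^\sharp$ from Proposition \ref{special}, and write $s^\sharp=gs+fs^*$. The functions $g$ and $f=\det(s,s^\sharp)$ are moderate on $U_\ell$. After passing to a subsequence, either $f$ is negligible on $U_0$ or $|f|_{r_0}=p^{o(n)}$.

In the first case, $f$ is negligible on $U_1$ by convexity. Hence $\nabla g$ is negligible on $U_0$, and $|g|_{r_0}\geq c$. Apply Lemma \ref{rankone} of the appendix with $b=0$. A negligible integer between $0$ and $n$ is zero. So $g-a$ is negligible on $U_1$, for some constants $a$ with $|a|\geq c$. Then $a(1-\beta^\sharp\alpha)s$ is negligible on the circle of radius $r_1$. Thus $\beta^\sharp\alpha\to1$, which gives (a).

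In the second case, \eqref{eq:matrices} shows that
\[
(\nabla-\kappa(y))f=\det(s,\nabla s^\sharp),\qquad
f-\beta^\sharp\alpha^{-1}\delta(y)\varphi(f)=\det\bigl(s,s^\sharp-\beta^\sharp\varphi(s^\sharp)\bigr).
\]
Both are negligible. By Lemma \ref{rankone}, $f-at^k$ is negligible on $U_1$, for some constants $a$ and some integers $k\geq0$ tending $p$-adically to $\kappa(y)$. We have $\varphi(t^k)=p^kt^k$ and $|at^k|_{r_1}\geq|at^k|_{r_0}=p^{o(n)}$. So the second identity, on the circle of radius $r_1$, gives $\beta^\sharp\alpha^{-1}\delta(y)p^k\to1$. Taking absolute values, we find $k=\eta+v_p(\alpha)$, which is (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
We may ignore the critical periods. Suppose first that $\eta\leq C$ along a subsequence. By Lemma \ref{wronskian}, each non-critical period satisfies $v_p(\alpha)\leq C$, or else lies at a point where $\kappa$ is an integer in $[0,v_p(\alpha)+C]$.

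Suppose instead that $\eta\to\infty$. Then (a) is impossible. Given two non-critical periods, at $y$ and $y'$, we can choose a subsequence along which (b) holds for both. Subtracting, we obtain
\[
\kappa(y)-\kappa(y')=v_p(\alpha)-v_p(\alpha')\in\ZZ .
\]
Fixing one period, we see that $\kappa$ takes only $O(h)$ values at the points which carry a non-critical period of slope at most $h$.

In both cases $X_0$ is sparse, by Lemma \ref{degree}. This contradiction proves the proposition, and with it Theorem \ref{local}.
\end{proof}

\section{Proof of the main result}

We return to rigid spaces over $L$. The weight map of $\CC$ factors through $\XX$, by means of the determinant. Let $\kappa$ be the Sen weight of the determinant, so that $\kappa=k-1$ at a classical form of weight $k$. We also write $\kappa$ for its pullback to $X$. As $X$ is connected, the weight is constant on $X$ if and only if $\kappa$ is. Recall that $|\alpha|\leq1$ on $\CC$.

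We need the following theorem of Kisin \cite[Theorem 6.3]{Kis03}. See \cite{Liu15} and \cite[\S4]{DL16} for arbitrary $p$ and $N$.

\begin{theorem}\label{kisin}
Let $(\tau,\alpha)\in\CC(\Qpbar)$, and let $V_\tau$ be the dual of the semisimple representation with pseudo-representation $\tau$. Then $V_\tau|_{G_{\Qp}}$ has Sen polynomial $T(T+\kappa(\tau))$, and $\dcris^+(V_\tau)^{\varphi=\alpha}\neq0$.
\end{theorem}

\subsection{Families of constant weight}

The next lemma is well known (compare \cite{Wan98}). We include the argument because we need it for arbitrary weights.

\begin{lemma}\label{wan}
In any fixed weight, $\CC$ has $O(h+1)$ points of slope at most $h$.
\end{lemma}

\begin{proof}
We may enlarge $N$ and work over $\Cp$. The finite slope forms of the given weight are sections of a line bundle on a smooth affinoid curve $Y'$. Since $U_p$ improves overconvergence, its action on these sections factors through restriction to a relatively compact affinoid $Y\subset Y'$.

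Choose a finite map $x$ from $Y'$ to the closed unit disk. The image of $Y$ meets only finitely many residue classes. After composing with a monic polynomial, we may therefore assume that $|x|\leq\rho<1$ on $Y$. The sections form a free $\Cp\langle x\rangle$-module, with basis $f_1,\dots,f_d$ say, and $|U_p(x^if_a)|\leq C\rho^i$. Hence the $k$-th coefficient of $\det(1-TU_p)$ has valuation at least $ck^2-Ck$. If exactly $k$ eigenvalues have slope at most $h$, this valuation is at most $kh$. So $k=O(h+1)$.
\end{proof}

If the weight is constant on $X$, then (2) of Theorem \ref{main} follows from Lemma \ref{wan}, because the fibers of $u$ have bounded size by Lemma \ref{degree}.

\subsection{Proof of Theorem \ref{main}}

If $u$ lifts, then $v_p(\alpha)$ is bounded on $X$, so $\mathcal N_u(h)$ is infinite for large $h$. Thus (1) and (2) exclude each other. To show that one of them holds, we may assume that $\kappa$ is nonconstant and that infinitely many points have finite slope. In particular $u$ is odd.

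By \cite[Theorem 5.1.2]{CM98}, an odd two-dimensional pseudo-representation over a smooth curve comes from a family of representations. If this family is generically absolutely irreducible, then so are all but finitely many of its fibers. Otherwise the pseudo-representation is a sum of two characters, which complex conjugation distinguishes, and we take the family to be their direct sum. Let $V$ be the dual family. In both cases $V_x$ is semisimple for $x$ outside a finite set $F$.

By Theorem \ref{kisin}, the Sen polynomial of $V$ equals $T(T+\kappa)$ at infinitely many points, and hence everywhere. Let $Z\subset X\times\Gm$ be the preimage of $\CC$, with its reduced structure. Theorems \ref{local} and \ref{kisin} give a constant $C$ such that
\begin{equation}\label{eq:count}
\#\{x:(x,\alpha)\in Z\text{ for some $\alpha$ with }C<v_p(\alpha)\leq h\}\leq Ch+\#F\qquad(h\geq C).
\end{equation}
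Since $|\alpha|\leq1$ on $Z$, no fiber of $Z\to X$ is all of $\Gm$. So the fibers are discrete and $\dim Z\leq1$. If $\dim Z=0$, then the affinoid $Z\cap\{0\leq v_p(\alpha)\leq C\}$ is finite, and (2) follows from \eqref{eq:count}.

Otherwise let $Z_1$ be the union of the one-dimensional components of $Z$. Each point of $Z_1$ has a neighborhood in $Z_1$ on which $v_p(\alpha)$ is constant, and the image of this neighborhood in $X$ is infinite. So \eqref{eq:count} implies that $0\leq v_p(\alpha)\leq C$ on $Z_1$. Hence $Z_1$ is closed in $X\times\mathbb P^1$, and is therefore finite over $X$. It is reduced and each of its components dominates $X$, so it is flat and generically \'etale over $X$.

If $x\notin F$ and $\kappa(x)\notin\ZZ$, then $V_x$ is not crystalline, so $\dcris^+(V_x)$ has dimension at most one. By Theorem \ref{kisin}, at most one point of $Z_1$ lies above such an $x$. Thus $Z_1\to X$ has degree one and is an isomorphism. Its inverse lifts $u$. The graph of any lift lies in $Z_1$, so the lift is unique. This proves the dichotomy.

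It remains to give the example. Let $\varepsilon$ be a nontrivial primitive Dirichlet character of $p$-power conductor. For $k\geq3$ with $\varepsilon(-1)=(-1)^k$, the Eisenstein series
\[
\sum_{m\geq1}\Bigl(\sum_{d\mid m}\varepsilon(m/d)\,d^{k-1}\Bigr)q^m
\]
has Galois representation $\varepsilon\oplus\chi^{k-1}$ and $U_p$-eigenvalue $p^{k-1}$. Fix one such weight $k_0$, and define $u$ on the closed unit disk by
\[
u(x)=\varepsilon\oplus\chi^{k_0-1}\bigl(\chi^{2p(p-1)}\bigr)^x .
\]
Each integer $x\geq0$ is a point of slope $k_0-1+2p(p-1)x$, so $\liminf\mathcal N_u(h)/h>0$. For $x\notin\QQ$ neither summand is crystalline, so $x$ does not have finite slope, by Theorem \ref{kisin}. Hence $u$ does not lift. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
The morphism $u$ is nonconstant on every connected affinoid open of $X$. In case (2) of Theorem \ref{main} there are only countably many points of finite slope. So $u$ lifts on some connected affinoid open $Y$. Any connected affinoid open which meets $Y$ shares uncountably many points with it, so $u$ lifts there too. As $X$ is connected, $u$ lifts on every connected affinoid open. The lifts glue by uniqueness, and uniqueness also gives the last assertion.
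\end{proof}

\appendix
\section{Two technical lemmas}

We keep the notation of Section 3, from \S\ref{sec:approx} on. The first lemma is a maximum principle for functions with poles at the integral weights.

\begin{lemma}\label{maximum}
Fix an integer $i\geq1$, a real number $a$ and a closed annulus $U$. Let $f$ be a sequence with $q_n^if\in\OO(X_0\times U)$. Suppose that $|f(\xi)|_U\leq p^{(a+o(1))n}$ for each $\xi\in X_0$ of type $2$. Then for every $\epsilon>0$,
\[
|f(y)|_U\leq p^{(a+i\epsilon+o(1))n}\qquad\text{uniformly for }y\in X_0\setminus\Omega(\epsilon).
\]
\end{lemma}

\begin{proof}
Fix $m\geq1$ and put $\rho=p^{1/2-m}$. Cover $X_0$ by the affinoids
\[
Y_b=\{|\kappa-b|\leq\rho\}\quad(0\leq b<p^m),\qquad Y_\infty=\{|\kappa-b|\geq\rho\text{ for all }0\leq b<p^m\}.
\]
Their Shilov boundaries form a finite set of points of type 2, independent of $n$. On $Y_\infty$ the function $q_n$ has no zeros, so the ordinary maximum principle applies.

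On $Y_b$, let $q$ be the product of the factors $\kappa-j$ of $q_n$ with $j\equiv b\pmod{p^m}$. There are $d\leq np^{-m}+1$ of them. The other factors have no zeros on $Y_b$, so $q^if$ is holomorphic there. We have $|q|\leq\rho^d$ on $Y_b$.

Let $y\in Y_b\setminus\Omega(\epsilon)$, and let $j_0$ be the nearest to $\kappa(y)$ of these $d$ integers. Each of the others satisfies $|\kappa(y)-j|\geq|j-j_0|$. Hence
\[
|q(y)|\geq p^{-\epsilon n}\,p^{-m(d-1)}\,|(d-1)!|\geq p^{-\epsilon n-(m+1)d}.
\]
The maximum principle for $q^if$ now gives $|f(y)|_U\leq p^{(a+o(1))n+i(\epsilon n+3d/2)}$. Since $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{rankone}
Let $b\in\Cp$, and let $f$ be a moderate sequence of functions on $U_\ell$ with $|f|_{r_0}=p^{o(n)}$. Suppose that $(\nabla-b)f$ is negligible on $U_0$. Then there are constants $a\in\Cp$ and integers $0\leq k<n$ such that $k-b$ is negligible and $f-at^k$ is negligible on $U_1$.
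\end{lemma}

\begin{proof}
Write $f=\sum a_jt^j$ at $z_0$. Since $\nabla t^j=jt^j$, Lemma \ref{trunc} gives $|(j-b)a_j|\leq C^jp^{-cn}$. Let $n'=\lfloor\epsilon n\rfloor$, where $\epsilon>0$ is small and fixed. Choose $k\in\{0,\dots,n'-1\}$ with $|k-b|$ minimal. The other $j<n'$ satisfy $|j-b|\geq|j-k|>1/n$. So, if $\epsilon$ is small enough,
\[
g=\sum_{j<n',\ j\neq k}a_jt^j
\]
is negligible on $U_\ell$.

The function $f-g$ is moderate and vanishes to order at least $k$ at $z_0$. By Lemma \ref{trunc}, $|f-g|_{r_0}\leq\theta^kp^{o(n)}$. As $|f-g|_{r_0}=p^{o(n)}$, this forces $k=o(n)$. Hence $a_kt^k$ is moderate on $U_\ell$, by Lemma \ref{trunc} again.

Now $f-g-a_kt^k$ is moderate and vanishes to order at least $n'$ at $z_0$, so it is negligible on $U_1$. Take $a=a_k$. Then $(k-b)at^k=(\nabla-b)(at^k)$ is negligible on $U_0$, while $|at^k|_{r_0}=p^{o(n)}$. So $k-b$ is negligible.
\end{proof}

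\end{document}
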